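\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
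\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\be}{\begin{enumerate}[(a)]}
\newcommand{\ee}{\end{enumerate}}
\let\leq=\leqslant
\let\geq=\geqslant

\begin{document}

\title[Irreducible locally analytic representations of $\GL_2$]{Irreducible admissible locally analytic representations of $\GL_2$ are holonomic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $L$ be a $p$-adic field. We prove that every irreducible admissible locally $L$-analytic representation of $\GL_2(L)$ has dimension at most one, and we construct supercuspidal ones with any given infinitesimal character.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

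Let $L \subseteq K$ be finite extensions of $\Qp$. Schneider and Teitelbaum \cite{ST03} introduced the abelian category of admissible locally $L$-analytic $K$-representations of a $p$-adic reductive group, together with a notion of dimension for its objects. Ardakov \cite{Ard} showed that, for a semisimple group, the objects with trivial infinitesimal character are anti-equivalent to the coadmissible equivariant $\cD$-modules on the rigid analytic flag variety.

For real groups, the localisation theorem of Beilinson and Bernstein \cite{BB} leads to a classification of the irreducible representations. The reason is that the equivariant $\cD$-modules in question are automatically \emph{holonomic}, since the group that acts has finitely many orbits on the flag variety. This mechanism is absent in the $p$-adic setting, and the conclusion fails as well. For example, if $\Gamma$ is a discrete cocompact subgroup of $\PGL_2(L)$, then each eigenspace of the Casimir operator in $C^{\la}(\Gamma \backslash \PGL_2(L), K)$ is admissible of dimension $2$, which is twice the dimension of the flag variety $\mathbb{P}^1$. So the first question about the \emph{irreducible} objects of the theory is whether they can be this large. Our main result says that for $\GL_2$ they cannot.

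\begin{MainThm}\label{ThmA} Every topologically irreducible admissible locally $L$-analytic representation of $\GL_2(L)$ has dimension at most $1$.
\end{MainThm}

There is no restriction on $p$, on $L$ or on the infinitesimal character, and the representation need not have anything to do with a Banach space representation. By \cite[Theorem C]{Ard}, it follows that the global sections of every simple coadmissible $\PGL_2(L)$-equivariant $\cD$-module on $\mathbb{P}^1$ have dimension at most $\dim \mathbb{P}^1$. We deduce Theorem \ref{ThmA} from an existence theorem for subrepresentations. The principal series $I(\delta)$ that it mentions are recalled in \S\ref{Notation}.

\begin{MainThm}\label{ThmB} Let $V$ be an admissible locally $L$-analytic representation of $\GL_2(L)$ with a central character and an infinitesimal character. If $V$ has dimension $2$, then there are infinitely many characters $\delta$, each defined over a finite extension $K'$ of $K$, that admit a non-zero continuous equivariant map $I(\delta) \to V \otimes_K K'$.
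\end{MainThm}

The idea of the proof is as follows. We localise the dual of $V$ to a disc in $\mathbb{P}^1$ and cut out the part that transforms by a highly ramified smooth character $\chi$. This gives a finitely generated module of positive rank over a Tate--Weyl algebra. Because $\chi$ is so ramified, the Hecke operator at $p$ turns into an \emph{isomorphism} between this module and its pullback along the contraction $x \mapsto \varpi x$ of the disc. We then show that any such isomorphism has infinitely many eigenvalues. To do this we compare a Fredholm determinant on an annulus with its conjugate by $x^n$. Conjugation by $x^n$ is a small perturbation when $n$ is $p$-adically small, and yet it shifts the number of zeros by a non-zero multiple of $n$.

The same picture suggests a way of making representations: one glues together the multivalued functions $x^s$ on a family of annuli indexed by the paths in the Bruhat--Tits tree. We show that the result is admissible, and obtain the following.

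\begin{MainThm}\label{ThmC} For every infinitesimal character there is, over a finite extension of $K$, a topologically irreducible admissible locally $L$-analytic representation of $\GL_2(L)$ with this infinitesimal character that is neither locally algebraic nor a subquotient of a principal series representation.
\end{MainThm}

These representations are quotients of an explicit and purely local family that depends on a character of the split torus; see Theorem \ref{Family}.

Dimension bounds were known for representations of particular origin. Schmidt and Strauch \cite{SS} treated the principal series and the representations that come from category $\cO$. For the locally analytic vectors in an admissible \emph{Banach} representation with an infinitesimal character, Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS} proved a bound that equals $1$ for $\GL_2(\Qp)$, and Sorgdrager \cite{Sor} obtained the optimal bound for $\GL_2(L)$ when $p > 2$; see \cite{Ding} for related finiteness results. These arguments use the Iwasawa algebra, which is not available for a general locally analytic representation. As for Theorem \ref{ThmC}, when $L = \Qp$ such representations are provided by the $p$-adic local Langlands correspondence \cite{Colmez}. For general $L$, admissible examples come from the Drinfeld coverings of the $p$-adic upper half plane \cite{AW23, QS}, but their infinitesimal characters are integral. Kisin and Strauch \cite{KS} constructed cuspidal families by compact induction, a method which does not yield admissibility.

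Several of our tools are adapted from earlier work. The map from a compact group to an algebra of differential operators is the trivialisation of \cite[\S 3.2]{Ard}. Lemma \ref{Hereditary} is a case of Bernstein's inequality from \cite{AW13}, and Proposition \ref{Faithful} is a relative of the main theorem of \cite{AW14}. Lemma \ref{Types} is the simplest case of the theory of principal series types \cite{Roche}. The regularity of slopes for highly ramified characters is familiar from the work of Liu, Wan and Xiao \cite{LWX}, whose proof relies on integral structures and classical forms. Proposition \ref{Adjunction} follows an argument of Emerton \cite{EmJ}, and the presentation in \S\ref{Construction} is modelled on the resolutions of Kohlhaase and Schraen \cite{KoS}.

Let us also say what is not proved here. We do not classify the irreducible representations, even for $\GL_2(\Qp)$. We do not decide whether the members of the family in Theorem \ref{Family} are themselves irreducible. Finally, when $L \neq \Qp$ our results concern locally $L$-analytic representations, and not all locally $\Qp$-analytic ones.

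Throughout, $\varpi$ is a uniformiser of $L$, $q = |\cO_L/\varpi\cO_L|$, and ``locally analytic'' means ``locally $L$-analytic''. We will replace $K$ by a finite extension whenever this is convenient.

\section{Algebraic background}

\subsection{Groups and representations}\label{Notation}
Let $G = \GL_2(L)$, with centre $Z$ and diagonal torus $T$. Let $T_0 = T \cap \GL_2(\cO_L)$, and let $G_n$ be the kernel of $\SL_2(\cO_L) \to \SL_2(\cO_L/\varpi^n)$. We write
\[ n(b) = \begin{pmatrix} 1 & b \\ 0 & 1 \end{pmatrix}, \qquad \bar{n}(c) = \begin{pmatrix} 1 & 0 \\ c & 1 \end{pmatrix}, \qquad t = \begin{pmatrix} \varpi^{-1} & 0 \\ 0 & 1 \end{pmatrix},\]
and $N = n(L)$, $N_i = n(\varpi^i \cO_L)$, $\bar{N}_i = \bar{n}(\varpi^i \cO_L)$. The entries of $g \in G$ are always called $a,b,c,d$, and $G$ acts on $\mathbb{P}^1$ from the right by $x \cdot g = (ax+c)/(bx+d)$. Let $\bfe, \bfh, \bff$ be the standard basis of $\fg = \mathfrak{sl}_2(K)$, and let $C = \bfh^2 + 2\bfh + 4 \bff\bfe$ be the Casimir element. A representation with a central character has an infinitesimal character precisely when $C$ acts on it by a scalar.

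Let $V$ be an admissible locally analytic representation of $G$ with a central character, and let $M$ be its strong dual, with the contragredient action. Then $M$ is a coadmissible module over the Fr\'echet--Stein algebra $D(J) = D(J,K) = \varprojlim D_r(J)$ for every compact open subgroup $J$ of $\SL_2(L)$. The \emph{dimension} of $V$ is
\[ \dim V = 3 - \min \{ i : \Ext^i_{D(J)}(M, D(J)) \neq 0 \}.\]
It does not depend on $J$, it is unchanged by finite extensions of $K$, and it does not increase on passing to subquotients \cite[\S 8]{ST03}, \cite{Schmidt}.

A locally analytic character $\eta$ of $L^\times$ has a \emph{weight} $s \in K$, defined by $\eta(1+y) = (1+y)^s$ for small $y$. Write a locally analytic character $\delta$ of $T$ in the form $\delta(\diag(a,d)) = \varepsilon(ad)\eta(d)$. The \emph{principal series} $I(\delta)$ is the space of locally analytic functions $f$ on $L^2 \setminus \{0\}$ with $f(yv) = \eta(y) f(v)$ for all $y \in L^\times$, and $G$ acts on it by $(gf)(v) = \varepsilon(\det g) f(vg)$. In terms of $f(x) := f(x,1)$,
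\[ (gf)(x) = \varepsilon(\det g)\, \eta(bx+d)\, f(x \cdot g).\]

\subsection{Laurent series and Tate--Weyl algebras}\label{Laurent}
For integers $i \leq j$, let $\cF[i,j]$ be the Banach space of Laurent series over $K$ that converge on the annulus $|\varpi|^j \leq |x| \leq |\varpi|^i$, and let $\cF[i] = \cF[i,i]$. Write $f^+ = \pr^+ f$ and $f^- = \pr^- f$ for the parts of $f$ of non-negative and of negative degree. Then
\[ \cF[i,j] = \cF^+[i] \oplus \cF^-[j],\]
and the inclusions $\cF^+[i] \to \cF^+[i+1]$ and $\cF^-[i+1] \to \cF^-[i]$ are compact. The formula $(\sigma f)(x) = f(x/\varpi)$ defines an isometry $\sigma : \cF[i] \to \cF[i+1]$.

We call an operator $\Phi : \cF[i] \to \cF[j]$ \emph{almost banded} if it is a norm limit of bounded operators whose matrices in the basis $\{x^n\}$ vanish outside a band around the diagonal. Such operators are stable under sums and products. For each of them, $\pr^+ \Phi \pr^-$ and $\pr^- \Phi \pr^+$ are limits of operators of finite rank, and are therefore compact.

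Let $\partial = d/dx$. We will use the two Tate--Weyl algebras
\[ A := K \langle x, \varpi^2 \partial \rangle \qquad\text{and}\qquad B := K \langle x/\varpi, \varpi^2 \partial \rangle. \]
Their unit balls reduce to commutative polynomial rings in two variables, so $A$ and $B$ are Noetherian domains. They act on $\cF[1]$ and $\cF[2]$ by almost banded operators that preserve the subspaces $\cF^+$. There are two injective homomorphisms $A \to B$: the inclusion $\iota$, and the map $\tau$ given by $\tau(x) = x/\varpi$ and $\tau(\partial) = \varpi \partial$. We have $\sigma(\alpha f) = \tau(\alpha)\sigma(f)$ for all $\alpha \in A$ and $f \in \cF[1]$.

\begin{lem}\label{Hereditary} Every finitely generated torsion-free $A$-module is stably free.
\end{lem}
\begin{proof} Let $A^\circ$ be the unit ball of $A$ and let $\bar{A}$ be its reduction. Let $P$ be any finitely generated $A$-module, let $P^\circ$ be a finitely generated $A^\circ$-lattice in $P$, and let $\bar{P}$ be its reduction. Now $\bar{P}$ has a finite free resolution of length at most $2$, and it lifts to a resolution of $P^\circ$ because $A^\circ$ is complete. So the reduction of $\Ext^2_{A^\circ}(P^\circ, A^\circ)$ is $\Ext^2_{\bar{A}}(\bar{P}, \bar{A})$, which is finite dimensional. Hence $\Ext^2_A(P,A)$ is finite dimensional over $K$. Taking the trace of $[\partial, x] = 1$ shows that it is zero. Thus every finitely generated $A$-module has projective dimension at most $1$. If $P$ is torsion-free then it embeds in a free module of finite rank, so it is projective. A projective module with a finite free resolution is stably free.
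\end{proof}

\subsection{Highly ramified characters}\label{TypesSect}
Let $m \geq 2$, and let $\chi_0 : L^\times \to K^\times$ be a character that is trivial on $1 + \varpi^{2m}\cO_L$ but not on $1 + \varpi^{2m-1}\cO_L$. Let $S$ be a subgroup of $ZT_0$ containing $T \cap G_m$, and consider the groups
\[ J = \bar{N}_m S N_m, \qquad J' = tJt^{-1} = \bar{N}_{m+1} S N_{m-1}, \qquad H = \bar{N}_m S N_{m-1}.\]
Both $J$ and $J'$ have index $q$ in $H$. The formula $\chi(g) = \chi_0(d)$ defines a character of $J$ and a character of $J'$, and $\chi(tgt^{-1}) = \chi(g)$ for $g \in J$. \textbf{In all sums over $u$ below, $u$ runs over a set of representatives for $\bar{N}_m / \bar{N}_{m+1}$.} These also represent $J / (J \cap J')$ and $H/J'$, and $\chi(u) = 1$.

\begin{lem}\label{Types} The map $\Ind_J^H \chi \to \Ind_{J'}^H \chi$ given by $[h] \mapsto \sum_u [hu]$ is an isomorphism of representations of $H$.
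\end{lem}
\begin{proof} The vector $\sum_u [u]$ is non-zero and $J$ acts on it by $\chi$, so the map is well defined and non-zero. Both sides have dimension $q$, so it is enough to show that $\Ind_J^H \chi$ is irreducible. It has the basis $[n(b)]$, where $b$ runs over $\varpi^{m-1}\cO_L / \varpi^m \cO_L$. For $c \in \varpi^m \cO_L$ we have
\[ n(-b)\bar{n}(c) n(b) = \begin{pmatrix} 1 - bc & -b^2 c \\ c & 1 + bc \end{pmatrix} \in J,\]
so $\bar{n}(c)$ acts on $[n(b)]$ by $\chi_0(1+bc)$. These $q$ characters of $\bar{N}_m$ are pairwise distinct, and $H$ permutes their eigenlines transitively.
\end{proof}

\section{Contractions}

\subsection{The operator $U$}
For $i = 1,2$, let $\cQ[i] = \cF[i] / \cF^+[i]$. This is a $B$-module. The inclusion $\cF^-[2] \to \cF^-[1]$ induces a compact $B$-linear map $\cQ[2] \to \cQ[1]$. Composing it with $\sigma$ gives a compact operator on $\cQ[2]$, which we still call $\sigma$.

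\begin{defn} A \emph{contraction} of a finitely generated $A$-module $P$ is a $B$-linear isomorphism
\[ \Psi : B \otimes_{A,\iota} P \longrightarrow B \otimes_{A,\tau} P.\]
\end{defn}

If $\psi \in \Hom_A(P, \cQ[2])$, then $\sigma \circ \psi$ is $\tau$-semilinear, so it extends to a $B$-linear map $B \otimes_{A,\tau} P \to \cQ[2]$. We compose this map with $\Psi$, restrict it to $P$, and call the result $U\psi$. This defines an operator $U$ on the Banach space $\Hom_A(P,\cQ[2])$.

For example, suppose that $P = A^k$. Then $\Psi$ is given by a matrix $\Phi \in \GL_k(B)$, and $U$ is the compact operator $\Phi \sigma$ on $\cQ[2]^k$. If $k = 1$ and $\Phi = 1$, then its eigenvalues are $\varpi, \varpi^2, \varpi^3, \ldots$.

\subsection{Counting eigenvalues}
We refer to \cite{Serre} and \cite[Part A]{Coleman} for Fredholm determinants. The determinant is defined on operators of the form $1 + \text{compact}$. It is multiplicative, invariant under conjugation and continuous in norm, also for families over an affinoid algebra.

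\begin{thm}\label{Count} Let $P$ be a finitely generated projective $A$-module of rank $r$, equipped with a contraction. Then $U$ is compact. For all positive integers $l$ divisible by a sufficiently large power of $p$, the number of eigenvalues $\alpha \in \bar{K}$ of $U$ with $|\alpha| \geq |\varpi|^l$, counted with multiplicity, is $rl + O(1)$.
\end{thm}
\begin{proof} By Lemma \ref{Hereditary}, $P \oplus A^{k-r} \cong A^k$ for some $k$. We give each additional copy of $A$ the contraction with $\Phi = 1$, which contributes exactly $l$ eigenvalues. So we may assume that $P = A^k$, with matrix $\Phi \in \GL_k(B)$.

\emph{Step 1: a family of determinants.} For $n \in \Z$, define
\[ \Theta_n := x^{-n} \Phi x^n \sigma : \cF[1]^k \to \cF[2]^k, \qquad F_n(z) := \res_2 - z\, \Theta_n \res_1 : \cF[1,2]^k \to \cF[2]^k,\]
where $\res_i$ denotes restriction to $\cF[i]^k$. We have $x^{-n}(\varpi^2 \partial) x^n = \varpi^2 \partial + n\varpi^2/x$, and $\varpi^2/x$ has norm $1$ on $\cF[2]$. Therefore $\Theta_n \to \Theta_0$ in norm as $n \to 0$ in $\Zp$. Next, let
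\[ R_n f := f^- - \pr^+ \Theta_n f^+ \qquad\text{and}\qquad \Delta_0(z) f := z f^+ + f^- \qquad \text{for } f \in \cF[1,2]^k.\]
The operator $\Theta_0$ maps $\cF^+[1]^k$ bijectively onto $\cF^+[2]^k$. So $R_0 : \cF[1,2]^k \to \cF[2]^k$ is invertible, and hence so is $R_n$ for all $p$-adically small $n$. We only consider such $n$ from now on. The difference
\[ F_n(z) f - R_n \Delta_0(z) f = \res_2 f^+ - z\, \Theta_n \res_1 f^- - z \pr^- \Theta_n f^+ \]
is a compact function of $f$ by \S\ref{Laurent}, because $\Theta_n$ is almost banded. Therefore
\[ \theta_n(z) := \det \left( \Delta_0(z)^{-1} R_n^{-1} F_n(z) \right)\]
is defined. It is a Laurent series that converges for all $z \neq 0$, and $\theta_n \to \theta_0$ uniformly on $|z| = 1$ as $n \to 0$ in $\Zp$.

\emph{Step 2: the case $n = 0$.} Both $F_0(z)$ and $R_0 \Delta_0(z)$ map $\cF^+[1]^k$ into $\cF^+[2]^k$. Computing the determinant on this subspace and on the quotient $\cQ[2]^k$ gives
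\begin{equation}\label{Factor} \theta_0(z) = \det(1 - z^{-1} U^+) \det(1 - zU),\end{equation}
where $U^+$ is the compact operator $\Theta_0^{-1} \res_2$ on $\cF^+[1]^k$. In particular, $\theta_0 \neq 0$.

\emph{Step 3: a functional equation.} Since $x^{-n} \sigma x^n = \varpi^{-n}\sigma$, we have $F_n(\varpi^{-n} z) = x^{-n} F_0(z) x^n$. Put $\Delta_n(z) := x^n \Delta_0(z) x^{-n}$. Conjugation by $x^n$ shows that
\[ \theta_n(\varpi^{-n} z) = \det\left( \Delta_n(z)^{-1} Q_n F_0(z) \right), \qquad\text{where } Q_n := x^n \Delta_0(\varpi^n) R_n^{-1} x^{-n}\]
is invertible and independent of $z$. The operator inside this determinant is the product
\[ \left( \Delta_n(z)^{-1} Q_n R_0 \Delta_0(z) \right) \cdot \left( \Delta_0(z)^{-1} R_0^{-1} F_0(z) \right).\]
The product and its second factor are congruent to $1$ modulo compact operators, so the first factor is as well. Taking $z = 1$, we see that $\gamma_n := \det(Q_n R_0)$ is defined, and it is non-zero. The operator $\Delta_0(z) \Delta_n(z)^{-1}$ is diagonal, differs from $1$ on only $k|n|_\infty$ basis vectors (here $|n|_\infty$ is the usual absolute value), and has determinant $z^{kn}$. Hence
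\begin{equation}\label{FunEq} \theta_n(\varpi^{-n} z) = \gamma_n\, z^{kn}\, \theta_0(z).\end{equation}

\emph{Step 4: counting zeros.} For a non-zero Laurent series $\theta = \sum a_j z^j$, let $\nu(\theta, R)$ be the largest $j$ for which $|a_j| R^j$ is maximal. Then $\theta$ has $\nu(\theta, R') - \nu(\theta,R)$ zeros in the region $R < |z| \leq R'$. By Step 1, $\nu(\theta_n, 1) = \nu(\theta_0,1)$ if $n$ is $p$-adically small. By (\ref{FunEq}), $\nu(\theta_n, 1) = kn + \nu(\theta_0, |\varpi|^n)$. Taking $n = -l$, we conclude that $\theta_0$ has exactly $kl$ zeros in the region $1 < |z| \leq |\varpi|^{-l}$. The first factor in (\ref{Factor}) has only finitely many zeros with $|z| > 1$, and the second has only finitely many with $|z| \leq 1$. The result follows.
\end{proof}

\section{Representations of dimension two}

\subsection{Distributions as differential operators}\label{BetaSect}
Fix $\kappa \in K$ and put $\lambda = \kappa(\kappa+2)$. There is a homomorphism $\rho : U(\fg) \to A$ given by
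\[ \rho(\bfe) = \kappa x - x^2 \partial, \qquad \rho(\bfh) = 2x \partial - \kappa, \qquad \rho(\bff) = \partial,\]
and it sends $C$ to $\lambda$. Fix $m$ so large that $\beta(g) := \exp \rho(\log g)$ defines a locally analytic group homomorphism $\beta : G_{m-1} \to A^\times$. On $\cF^+[0]$, $\cF[1]$ and $\cF[2]$, it acts by
\[ (\beta(g) f)(x) = (bx+d)^\kappa f(x \cdot g).\]
By \cite[Theorem 2.2]{ST02}, $\beta$ extends to a continuous algebra homomorphism $D(G_{m-1}) \to A$. Until the end of this section we use the notation of \S\ref{TypesSect} with $S = T \cap G_m$. Thus $J = G_m$ and $H \leq G_{m-1}$, and $\tau(\beta(g)) = \beta(tgt^{-1})$ in $B$ for all $g \in J$.

\begin{prop}\label{Faithful} \hspace{2em}
\be \item The element $C - \lambda$ is not a zero-divisor in $D(J)$.
\item The kernel of $\beta : D(J) \to A$ is $(C - \lambda) D(J)$.
\ee\end{prop}
\begin{proof} Let $\widehat{U}_i$ be the affinoid enveloping algebra of the $\cO_K$-Lie lattice spanned by $\varpi^i \bfe$, $\varpi^i \bfh/2$ and $\varpi^i \bff$. It is a Noetherian domain. Fix $r$, and choose $i$ so large that $\varpi^{2i}\lambda/4 \in \cO_K$ and that the maps from $U(\fg)$ to $D_r(J)$ and to $A$ extend continuously to $\widehat{U}_i$. For $n$ sufficiently large, $g \mapsto \exp(\log g)$ extends to a homomorphism $D(G_n) \to \widehat{U}_i$, and the maps from $D(G_n)$ to $D_r(J)$ and to $A$ both factor through it. Every $\mu \in D(J)$ can be written uniquely as $\sum_{g \in J/G_n} g \mu_g$ with $\mu_g \in D(G_n)$.

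(a) If $(C - \lambda)\mu = 0$, then $(C - \lambda)\mu_g = 0$ for each $g$. So each $\mu_g$ maps to zero in $\widehat{U}_i$, and $\mu$ maps to zero in $D_r(J)$. This holds for every $r$, so $\mu = 0$.

(b) We first show that the kernel of $\widehat{U}_i \to A$ is generated by $C - \lambda$. Modulo $C - \lambda$, every element of $\widehat{U}_i$ is a convergent sum $\sum_{j \geq 0} \bfe^j p_j + \sum_{j > 0} \bff^j p_{-j}$ with $p_j \in K \langle \varpi^i \bfh/2 \rangle$. Apply it to $x^l$ for $l \geq 0$. The coefficient of $x^{l+j}$ in the result is the value of $p_j$ at $\bfh = 2l - \kappa$, multiplied by a non-zero polynomial in $l$. So if the sum acts by zero, then each $p_j$ has infinitely many zeros in a closed disc, and $p_j = 0$.

Now suppose that $\beta(\mu) = 0$. We claim that $\beta(\mu|_{\Omega}) = 0$ for every compact open subset $\Omega$ of $J$. Let $L'$ be a cubic extension of $L$; in proving the claim we may assume that $L' \subseteq K$. Let $y \in \cO_{L'} \setminus \cO_L$. Then
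\[ \int_J (by+d)^\kappa f(y \cdot g) \, d\mu(g) = 0\]
for every polynomial $f$. The same holds for every locally $L'$-analytic function $f$ on $\cO_{L'}$, because the polynomials are dense \cite{Amice}. The fixed points of a non-trivial element of $J$ have degree at most $2$ over $L$, so $g \mapsto y \cdot g$ is injective. We can therefore multiply a polynomial $f$ by a locally constant function that equals $1$ on $y \cdot \Omega$ and $0$ on $y \cdot (J \setminus \Omega)$. This shows that the series $\beta(\mu|_\Omega) f \in \cF^+[0]$ vanishes at $y$. There are infinitely many choices of $y$, so the series is zero. As $A$ acts faithfully on $\cF^+[0]$, the claim follows.

By the claim, $\beta(\mu_g) = 0$ for each $g$. So each $\mu_g$ maps into $(C-\lambda)\widehat{U}_i$, and $\mu$ maps into $(C - \lambda)D_r(J)$. This holds for every $r$, and $D(J)/(C-\lambda)$ is coadmissible, so $\mu \in (C-\lambda)D(J)$.
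\end{proof}

\begin{cor}\label{DimCrit} Let $V$ be an admissible representation of $G$ with a central character, on which $C$ acts by $\lambda$, and let $M$ be its dual.
\be \item $\dim V \leq 2$, with equality if and only if $\Hom_{D(J)}(M, D(J)/(C-\lambda)) \neq 0$.
\item If $V$ is a principal series representation, then $\dim V \leq 1$.
\ee\end{cor}
\begin{proof} (a) The central element $C - \lambda$ kills $M$ and is not a zero-divisor. Hence $\Hom_{D(J)}(M, D(J)) = 0$ and $\Ext^1_{D(J)}(M, D(J)) \cong \Hom_{D(J)}(M, D(J)/(C-\lambda))$.

(b) Since $J$ has finitely many orbits on $\mathbb{P}^1(L)$, the module $M$ is generated by finitely many evaluation functionals. Each of them is killed by a non-zero nilpotent element of $\fg$, whose image in $A$ is non-zero. But $D(J)/(C-\lambda)$ embeds in the domain $A$, so every homomorphism from $M$ to it kills these generators.
\end{proof}

\subsection{Localisation at a highly ramified character}
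Let $V$ and $M$ be as in Corollary \ref{DimCrit}, and choose a character $\chi_0$ as in \S\ref{TypesSect}. The locally analytic homomorphisms $\chi\beta : J \to A^\times$ and $\chi\beta : J' \to A^\times$ extend to $D(J)$ and $D(J')$. We define
\[ M_\chi := A \underset{D(J), \chi\beta}{\otimes} M.\]
This $A$-module is finitely generated, because $\chi\beta$ factors through some $D_r(J)$ and $M$ is coadmissible. The elements of $\Hom_A(M_\chi, \cQ[2])$ are the $D(J)$-linear maps $\psi : M \to \cQ[2]$, where $D(J)$ acts on $\cQ[2]$ through $\chi\beta$. They are continuous.

\begin{prop}\label{Contraction} \hspace{2em}
\be \item $M_\chi$ has a contraction for which $(U\psi)(v) = \sum_u \beta(u)\, \sigma\, \psi(t^{-1}u^{-1}v)$ for all $v \in M$.
\item If $\dim V = 2$, then $M_\chi$ has positive rank.
\ee\end{prop}
\begin{proof} (a) The group $G_{2m}$ is normal in $H$ and contained in $J \cap J'$, and $\chi$ is trivial on it. Let $Y := B \otimes_{D(G_{2m}), \beta} M$. The finite group $H / G_{2m}$ acts on $Y$ by $B$-linear maps:
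\[ h(\alpha \otimes v) := \alpha \beta(h)^{-1} \otimes hv.\]
Let $Y_J$ and $Y_{J'}$ be the largest quotients of $Y$ on which $J$ and $J'$, respectively, act through $\chi$. Since $D(J)$ is generated by $J$ and $D(G_{2m})$, and similarly for $J'$, we have
\[ Y_J = B \underset{D(J),\chi\beta}{\otimes} M = B \otimes_{A,\iota} M_\chi \qquad\text{and}\qquad Y_{J'} = B \underset{D(J'),\chi\beta}{\otimes} M.\]
Because $\tau \circ \chi\beta = \chi\beta \circ \Ad(t)$, the map $\alpha \otimes v \mapsto \alpha \otimes tv$ is an isomorphism $B \otimes_{A,\tau} M_\chi \to Y_{J'}$. On the other hand, $Y_J$ is the space of $H$-coinvariants of $Y \otimes \Ind_J^H \chi^{-1}$, and similarly for $J'$. So Lemma \ref{Types}, applied to $\chi^{-1}$, shows that $y \mapsto \sum_u u^{-1}y$ induces an isomorphism $Y_J \to Y_{J'}$. Putting these together, we obtain a contraction with
\[ \Psi(1 \otimes v) = \sum_u \beta(u) \otimes t^{-1}u^{-1}v.\]

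(b) Twisting by the smooth character $\chi$ is an automorphism of $D(J)$ that fixes $C$. So $\chi\beta$ embeds $D(J)/(C-\lambda)$ in $A$, by Proposition \ref{Faithful}(b). Corollary \ref{DimCrit}(a) now provides a non-zero $A$-linear map $M_\chi \to A$.
\end{proof}

\subsection{Maps from the principal series}
Let $\kappa' = -2-\kappa$, and let $J$ act on $\cF^+[2]$ by
\begin{equation}\label{DualAction} (gf)(x) = \chi(g)^{-1} (bx+d)^{\kappa'} f(x \cdot g).\end{equation}

\begin{prop}\label{Adjunction} Let $z \in K^\times$. Suppose that $\varphi : \cF^+[2] \to V$ is a non-zero continuous $J$-equivariant map such that
\begin{equation}\label{Eigen} \varphi(f) = z \sum_u ut\, \varphi(\sigma^{-1}u^{-1}f) \qquad\text{for all } f \in \cF^+[2].\end{equation}
Then, after a finite extension of $K$, there are a locally analytic character $\delta$ of $T$ with $\delta(t) = z^{-1}$ and a non-zero continuous $G$-equivariant map $I(\delta) \to V$.
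\end{prop}
\begin{proof} For $s = \diag(a,d) \in ZT_0$, write $f_s(x) = f(ax/d)$. The group $ZT_0$ acts on the space of $J$-equivariant solutions of (\ref{Eigen}) by $(s * \varphi)(f_s) = s\varphi(f)$. Its open subgroup $Z(T \cap J)$ has finite index and acts through a locally analytic character. So we may assume that $\varphi$ is an eigenvector for $ZT_0$, with character $\delta$ say. We extend $\delta$ to $T$ by $\delta(t) = z^{-1}$.

Let $D = \varpi^m \cO_L$, and identify $C^{\la}(D)$ with the space of elements of $I(\delta)$ that are supported in $D$. Then $J$ acts on $C^{\la}(D)$ by the formula (\ref{DualAction}), because $\chi_0(bx+d) = \chi_0(d)$ for $g \in J$ and $x \in D$. An element $s \in ZT_0$ acts by $f \mapsto \delta(s) f_s$. For $f \in C^{\la}(D)$, we define
\[ \tilde\varphi(f) := z^j \sum_{c \in D/\varpi^j D} \bar{n}(c)\, t^j \varphi\left( f(\varpi^j x - c) \right),\]
where $j$ is so large that each function $f(\varpi^j x - c)$ on $D$ is given by an element of $\cF^+[2]$. By (\ref{Eigen}), this is independent of $j$ and defines a continuous extension of $\varphi$. Since the polynomials are dense in $C^{\la}(D)$, the map $\tilde\varphi$ is equivariant for $J$ and $ZT_0$. The formula also shows that $\tilde\varphi(tf) = t\tilde\varphi(f)$ for all $f \in C^{\la}(D)$.

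We claim that $\tilde\varphi(gf) = g \tilde\varphi(f)$ whenever $g \in G$ and both $f$ and $gf$ are supported in $D$. By a partition of unity, it is enough to prove this when $f$ is supported in a sufficiently small neighbourhood of a given point of $D$ that $g$ moves into $D$. Multiplying $g$ on both sides by elements of $\bar{N}_m$, we may assume that this point is $0$ and that $g$ fixes it. Then $g = t^i s\, n(b)$ for some $i \in \Z$, $s \in ZT_0$ and $b \in L$. Choose $j \geq \max(0,-i)$ such that $n(\varpi^j b) \in J$. We may assume that $f = t^j f'$ with $f' \in C^{\la}(D)$. Since $gt^j = t^{i+j} s\, n(\varpi^j b)$, we obtain $\tilde\varphi(gf) = g t^j \tilde\varphi(f') = g \tilde\varphi(f)$, as claimed.

Every element of $I(\delta)$ is a finite sum $\sum g_i f_i$ with $g_i \in G$ and $f_i \in C^{\la}(D)$. By the claim and another partition of unity, $\sum g_i \tilde\varphi(f_i)$ does not depend on the choice of this expression. This defines the required map.
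\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}] After enlarging $K$, we may assume that $C$ acts by $\kappa(\kappa+2)$ with $\kappa \in K$. By Lemma \ref{Hereditary}, $M_\chi$ is the direct sum of its torsion submodule and a projective module $P$, and $P$ has positive rank by Proposition \ref{Contraction}(b). Base change along $\iota$ or $\tau$ preserves both torsion modules and projective modules. So the contraction of $M_\chi$ induces a contraction of its quotient $P$. By Theorem \ref{Count}, the operator $U$ on $\Hom_A(P, \cQ[2]) \subseteq \Hom_A(M_\chi, \cQ[2])$ has infinitely many distinct non-zero eigenvalues.

Let $\alpha$ be one of them, enlarge $K$ to contain it, and let $\psi : M \to \cQ[2]$ be an eigenvector. Consider the pairing $\langle w, f \rangle = \Res(wf\, dx)$ between $\cQ[2]$ and $\cF^+[2]$. It is non-degenerate. Because $\kappa + \kappa' = -2$, it is $J$-invariant for the actions $\chi\beta$ and (\ref{DualAction}), and it satisfies $\langle \sigma w, f \rangle = \varpi \langle w, \sigma^{-1} f\rangle$. Since $V$ is reflexive, the transpose of $\psi$ is a non-zero continuous $J$-equivariant map $\varphi : \cF^+[2] \to V$. By Proposition \ref{Contraction}(a), it satisfies (\ref{Eigen}) with $z = \varpi/\alpha$. Proposition \ref{Adjunction} now gives a non-zero map from some $I(\delta)$ with $\delta(t) = \alpha/\varpi$.
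\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}] Let $V$ be topologically irreducible and admissible. By a theorem of Dospinescu and Schraen \cite{DS}, its algebra of continuous endomorphisms is a division algebra of finite dimension over $K$. We regard $V$ as a representation over the subfield generated by the images of $Z$ and $C$. It then has a central character and an infinitesimal character, so $\dim V \leq 2$.

Suppose that $\dim V = 2$. By Theorem \ref{ThmB}, there is a non-zero map $I(\delta) \to V \otimes_K K'$. Composing with a suitable $K$-linear projection, we obtain a non-zero map $I(\delta) \to V$ of admissible representations over $K$. Its image is closed, so it is surjective. Hence $\dim V \leq \dim I(\delta) \leq 1$ by Corollary \ref{DimCrit}(b), a contradiction.
\end{proof}

\section{Supercuspidal representations}

\subsection{The construction}\label{Construction}
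Let $\delta_1, \delta_2$ be locally analytic characters of $L^\times$ whose weights $s_1, s_2$ do \emph{not} lie in $\Zp$. We now use the notation of \S\ref{TypesSect} with $S = ZT_0$. For $m$ sufficiently large and $-1 \leq i \leq j \leq 1$, the group $H$ acts on $\cF[i,j]$ by
\[ (gf)(x) = \delta_1(a)\delta_2(d) \left(1 + \frac{c}{ax}\right)^{s_1} \left(1 + \frac{bx}{d}\right)^{s_2} f(x \cdot g).\]
This is the natural action on the homogeneous expressions $\delta_1(x)\delta_2(y)f(x/y)$. Accordingly we write $tf := \delta_1(\varpi)^{-1}\sigma f$, so that $t(gf) = (tgt^{-1})(tf)$ for $g \in J$. Taylor's formula shows that the elements of $H$ act on each $\cF[i]$ by almost banded operators. The Lie algebra acts by
\[ \bfe\, x^l = (s_2 - l) x^{l+1}, \qquad \bff\, x^l = (s_1 + l)x^{l-1}, \qquad \bfh\, x^l = (s_1 - s_2 + 2l) x^l.\]
So $C$ acts by $\kappa(\kappa+2)$, where $\kappa = s_1 + s_2$. Since $s_1, s_2 \notin \Zp$, both $\bfe$ and $\bff$ have bounded inverses. We take $m$ so large that, on both $\cF[0]$ and $\cF[0,1]$,
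\begin{equation}\label{LargeM} \begin{gathered} \|g - 1\| < |p|^{1/(p-1)} \quad\text{for all } g \in G_m, \quad\text{and} \\ |\varpi|^{m-1} \max(\|\bfe\|, \|\bfh\|, \|\bff\|) \max(\|\bfe^{-1}\|, \|\bff^{-1}\|) < 1.\end{gathered}\end{equation}

Choose $\chi_0$ as in \S\ref{TypesSect}, and let $W[i,j] := \ind_J^G(\chi \otimes \cF[i,j])$ be the compact induction. It is the algebraic direct sum of copies of $\cF[i,j]$ indexed by $G/J$, and we write its elementary vectors as $[g,f]$. Now $J$ is the stabiliser of an oriented path $\gamma_0$ of length $2m$ in the Bruhat--Tits tree of $G$, so $G/J$ is the set of all such paths. We orient $\gamma_0$ so that $t\gamma_0$ is obtained from it by moving one step forwards. Then $H$ is the stabiliser of the common part of $\gamma_0$ and $t\gamma_0$.

\begin{lem}\label{Invertible} For $-1 \leq i \leq j \leq 0$, the formula $\mathsf{U}[g,f] = \sum_u [gut, t^{-1}u^{-1}f]$ defines a $G$-equivariant bijection $\mathsf{U} : W[i+1,j+1] \to W[i,j]$. For each oriented path $\xi$ of length $2m-1$, it maps the sum of the components indexed by the paths that end with $\xi$ onto the sum of those indexed by the paths that begin with $\xi$.
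\end{lem}
\begin{proof} Write $\cF = \cF[i+1,j+1]$. The map $[gt, t^{-1}f] \mapsto [g,f]$ identifies $W[i,j]$ with $\ind_{J'}^G(\chi \otimes \cF)$. Since $H$ acts on $\cF$, we have $\Ind_J^H(\chi \otimes \cF) \cong (\Ind_J^H \chi) \otimes \cF$, and similarly for $J'$. Under these identifications, $\mathsf{U}$ is obtained from the isomorphism of Lemma \ref{Types} by tensoring with $\cF$ and inducing from $H$ to $G$.
\end{proof}

\begin{defn} Let $W^1 = W[0,1]$ and $W^0 = W[0,0]$, and let
\[ \mathsf{d} := \res_0 - \mathsf{U} \res_1 : W^1 \longrightarrow W^0.\]
We define $V(\delta_1,\delta_2,\chi_0) := W^0 / \mathsf{d}W^1$.
\end{defn}

\begin{thm}\label{Family} Let $V = V(\delta_1,\delta_2,\chi_0)$.
\be \item $V$ is a non-zero admissible locally analytic representation of $G$. It has central character $\delta_1\delta_2\chi_0$, and $C$ acts on it by $\kappa(\kappa+2)$.
\item $V$ is admissible even as a representation of a non-split torus in $\SL_2(L)$.
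\item $V$ has a topologically irreducible quotient.
\item No topologically irreducible quotient of $V$ is locally algebraic, and none is a subquotient of a principal series representation.
\ee\end{thm}

Theorem \ref{ThmC} follows, because every $\kappa$ can be written as $s_1 + s_2$ with $s_1,s_2 \notin \Zp$ after a finite extension of $K$. The rest of the paper is devoted to the proof of Theorem \ref{Family}.

\subsection{The topology on $V$}
Let $v_0$ be the vertex fixed by $\GL_2(\cO_L)$, and let $\ell(\gamma)$ be the largest distance from $v_0$ to a vertex of the path $\gamma$. Let $W^i_R \subset W^i$ be the sum of the components with $\ell(\gamma) \leq R$. This is a Banach space on which $\GL_2(\cO_L)$ acts locally analytically, and $\mathsf{d}W^1_R \subseteq W^0_{R+1}$.

\begin{lem}\label{Support} Let $y \in W^1$ be non-zero. Then $\mathsf{d}y$ has at least two non-zero components, and if $\mathsf{d}y \in W^0_R$ then $y \in W^1_R$.
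\end{lem}
\begin{proof} Let $\mathcal{T}$ be the smallest subtree containing all the paths in the support of $y$, and let $w$ be a leaf of $\mathcal{T}$. Then $w$ is an endpoint of some $\gamma$ with $y_\gamma \neq 0$. Note that $\res_0$ and $\res_1$ are injective.

If $w$ is the last vertex of $\gamma$, then by Lemma \ref{Invertible}, $\mathsf{U}\res_1 y$ is non-zero at some forward shift $\gamma_w$ of $\gamma$. This path leaves $\mathcal{T}$ at $w$, so $y_{\gamma_w} = 0$ and $(\mathsf{d}y)_{\gamma_w} \neq 0$. If $w$ is the first vertex of $\gamma$, then $y$ vanishes at every backward shift of $\gamma$. So $(\mathsf{d}y)_\gamma = \res_0 y_\gamma \neq 0$, and we put $\gamma_w = \gamma$.

In both cases $\gamma_w$ contains $w$ and determines it. The first statement follows because $\mathcal{T}$ has at least two leaves. For the second, take $w$ to be a vertex of $\mathcal{T}$ as far from $v_0$ as possible.
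\end{proof}

In particular, $\mathsf{d}$ is injective and $\cF[0]$ embeds in $V$, so $V \neq 0$. Let $V_R$ be the image of $W^0_R$ in $V$.

\begin{prop}\label{CompactType} \hspace{2em}
\be \item The map $\mathsf{d} : W^1_R \to W^0_{R+1}$ has closed image, and $V_R$ is a Banach space.
\item The inclusions $V_R \to V_{R+1}$ are compact.
\ee\end{prop}
\begin{proof} We choose representatives for $G/J$, and use them to let $\pr^\pm$ act on each component. The matrix entries of $\mathsf{U}$ and $\mathsf{U}^{-1}$ on the circles $\cF[i]$ are almost banded, being linear combinations of products of $t^{\pm 1}$ and elements of $H$.

(a) Modulo compact operators on $W^1_R$, we have $\mathsf{d}y \equiv y^+ - \mathsf{U}y^-$. Hence $\pr^+ \mathsf{d}y \equiv y^+$ and $\pr^- \mathsf{U}^{-1} \pr^- \mathsf{d}y \equiv -y^-$. So $\mathsf{d}$ has a left inverse modulo compact operators, and therefore has closed image. By Lemma \ref{Support}, the kernel of $W^0_R \to V_R$ is $W^0_R \cap \mathsf{d}W^1_R$, which is closed.

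(b) Let $f \in W^0_R$. Then $f^+ \in W^1_R$, so $f^+$ has the same image in $V$ as $\mathsf{U}\res_1 f^+ \in W^0_{R+1}$. Next, $f^- \in W[-1,0]$, so $y := \mathsf{U}^{-1}f^-$ lies in $W^1_{R+1}$. Therefore $f^-$ has the same image in $V$ as $\res_0 y = \mathsf{U}^{-1}\res_{-1}f^- \in W^0_{R+1}$. Both $\res_1 f^+$ and $\res_{-1} f^-$ are compact functions of $f$.
\end{proof}

Thus $V = \varinjlim V_R$ is a locally analytic representation of $G$ on a space of compact type.

\subsection{Admissibility}
For $Y = Y_e \bfe + Y_h \bfh + Y_f \bff \in \mathfrak{sl}_2(L)$, let $|Y| = \max(|Y_e|,|Y_h|,|Y_f|)$. The next lemma is the reason for our assumptions on $s_1$, $s_2$ and $\chi_0$.

\begin{lem}\label{Dichotomy} There are constants $\epsilon, c_0 > 0$ with the following property. If $Y \neq 0$ and $|\det Y| \leq \epsilon |Y|^2$, then at least one of the following statements holds on both $\chi \otimes \cF[0]$ and $\chi \otimes \cF[0,1]$.
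\begin{enumerate}[(i)]
\item $Y$ acts invertibly, and $\|Y^{-1}\| \leq c_0/|Y|$.
\item There is some $w \in L$ with $|wY| \leq |\varpi|^m$ such that $\exp(wY) \in J$ acts by $\zeta(1 + \vartheta)$, where $\zeta$ is a primitive $p$-th root of unity and $\|\vartheta\| < |\zeta - 1|$.
\end{enumerate}
\end{lem}
\begin{proof} Suppose that $|Y_h| \geq |\varpi|^{m-1}|Y|$. Choose $w$ such that $wY_h \in \varpi^{2m-1}\cO_L$ and $\zeta := \chi_0(1 - wY_h) \neq 1$. Then $|wY| \leq |\varpi|^m$. Since $Y^2 = -\det Y$, we have $\exp(wY) \equiv 1 + wY \bmod \varpi^{2m}$ if $\epsilon$ is small enough. So $\chi(\exp(wY)) = \zeta$, and (ii) holds by (\ref{LargeM}).

Otherwise $|Y_h| < |\varpi|^{m-1}|Y|$. Since $Y_eY_f = -\det Y - Y_h^2$, for small $\epsilon$ one of $Y_e$ and $Y_f$ has absolute value $|Y|$ and the other has absolute value at most $|\varpi|^{m-1}|Y|$. So (i) holds by (\ref{LargeM}).
\end{proof}

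Fix $X \in \mathfrak{sl}_2(\cO_L)$ such that $-\det X$ is not a square in $L$. For all large $n$, $E_n := \exp(\varpi^n \cO_L X)$ is an open subgroup of a non-split torus, and $E_n \cong \cO_L$.

\begin{prop}\label{Bounded} For each such $n$, all the $E_n$-analytic vectors of $V$ lie in a single $V_R$.
\end{prop}
\begin{proof} Let $\cC$ be the Banach space of rigid analytic functions on $E_n$. Write $\widetilde{W}^i_R := W^i_R \widehat\otimes \cC$ and $\widetilde{W}^i := \bigcup_R \widetilde{W}^i_R$, with the diagonal action of $E_n$. These are modules over the commutative ring $K[E_n] \otimes K[X]$. Let $\mathfrak{a}$ be the augmentation ideal of this ring. The module $\widetilde{W}^i$ is the direct sum of submodules $\widetilde{W}^i(o)$ indexed by the orbits $o$ of $E_n$ on $G/J$, and $\ell$ is constant on each orbit.

We claim that there is some $R$ such that, for each orbit $o$ with $\ell(o) > R$, some element of $\mathfrak{a}$ acts invertibly on $\widetilde{W}^0(o)$ and $\widetilde{W}^1(o)$. Let $o$ be the orbit of $gJ$, and let $Y = \Ad(g^{-1})X$. Then $\det Y = \det X$, and $|Y| \to \infty$ as $\ell(o) \to \infty$ because the centraliser of $X$ is compact modulo $Z$. So Lemma \ref{Dichotomy} applies when $\ell(o)$ is large. In case (i), $X$ acts invertibly as soon as $|Y|/c_0$ exceeds the norm of $X$ on $\cC$. In case (ii), $|w| \leq |\varpi|^m/|Y|$ is small. So $\exp(wX)$ lies in $E_n$, it fixes each element of $o$, and its action on $\cC$ differs from $1$ by less than $|\zeta - 1|$. Hence $\exp(wX) - 1$ acts invertibly. This proves the claim.

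Now let $v \in V$ be $E_n$-analytic. Its orbit map is an element of $V_{R'} \widehat\otimes \cC$, for some $R'$, that is killed by $\mathfrak{a}$. Lift it to $y \in \widetilde{W}^0_{R'}$. By Lemma \ref{Support} and Proposition \ref{CompactType}(a), for each $\alpha \in \mathfrak{a}$ there is a unique $y_\alpha \in \widetilde{W}^1_{R'}$ with $\alpha y = \mathsf{d}y_\alpha$. Uniqueness implies that $\alpha' y_\alpha = \alpha y_{\alpha'}$ for all $\alpha, \alpha' \in \mathfrak{a}$. For each orbit $o$ with $R < \ell(o) \leq R'$, choose $\alpha_o$ as in the claim, and let $y(o)$ be the result of applying $\alpha_o^{-1}$ to the $o$-component of $y_{\alpha_o}$. Then the $o$-component of $y_\alpha$ is $\alpha y(o)$ for every $\alpha$. After replacing $y$ by $y - \mathsf{d}\sum_o y(o)$, we therefore have $\mathfrak{a}y \subseteq \mathsf{d}\widetilde{W}^1_R \subseteq \widetilde{W}^0_{R+1}$. So the components of $y$ with $\ell(o) > R+1$ are killed by $\mathfrak{a}$, and they vanish by the claim. Hence $v \in V_{R+1}$.
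\end{proof}

\begin{proof}[Proof of Theorem \ref{Family}(a,b)] Let $\Lambda$ be an analytic open subgroup, in the sense of \cite{Em}, either of $\SL_2(\cO_L)$ or of some $E_n$. By \cite[\S 6.1]{Em}, it is enough to show that the space $V_{\Lambda-\an}$ of $\Lambda$-analytic vectors admits a closed $\Lambda$-equivariant embedding into a finite direct sum of copies of $C^{\an}(\Lambda,K)$.

By definition, $V_{\Lambda-\an}$ is the inductive limit of the Banach spaces $(V_{R'})_{\Lambda-\an}$, which are normed as closed subspaces of $C^{\an}(\Lambda,K) \widehat\otimes V_{R'}$ by means of the orbit maps. By Proposition \ref{Bounded}, they all lie in a single $V_R$, and the closed graph theorem shows that they map to it continuously. Since $\Lambda$ acts analytically on each of them, they are equal to $(V_R)_{\Lambda-\an}$ for all $R' \geq R$, with equivalent norms. In particular, composing the orbit map with the inclusion $V_R \to V_{R+1}$ gives a closed embedding
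\[ V_{\Lambda-\an} \longrightarrow C^{\an}(\Lambda,K) \widehat\otimes V_{R+1}.\]
The inclusion is compact, so it is a norm limit of maps of finite rank. Replacing it by a sufficiently close map of finite rank gives another closed embedding. This embedding is $\Lambda$-equivariant for the right regular action, and takes values in a finite direct sum of copies of $C^{\an}(\Lambda,K)$. The statements about the central character and $C$ already hold on $W^0$.
\end{proof}

\subsection{Irreducible quotients}
\begin{proof}[Proof of Theorem \ref{Family}(c,d)] Let $V'$ be a non-zero quotient of $V$ by a closed subrepresentation. Let $V'_{\mathrm{fin}}$ be its subspace of $U(\fg)$-finite vectors. At most one finite dimensional simple $\fg$-module has the infinitesimal character of $V$. So $V'_{\mathrm{fin}}$ is a closed subrepresentation, and it is killed by a power of $\bfe$. The image of $\cF[0]$ generates $V'$, and $\bfe$ is surjective on $\cF[0]$. Hence $V'_{\mathrm{fin}} \neq V'$. In particular, $V'$ is not locally algebraic.

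The algebra $D(E_n)$ is the ring of functions on a smooth connected rigid analytic curve \cite{ST01}. By part (b), the dual of each closed subquotient of $V$ is a coherent sheaf on this curve. It therefore has a rank, which is additive in short exact sequences. If a $G$-stable closed subquotient has rank zero, then $X$ acts locally finitely on it, and so do all the conjugates of $X$. These conjugates contain a basis of $\fg$, so by the Poincar\'e--Birkhoff--Witt theorem the subquotient is $U(\fg)$-finite. Now choose $V' \neq 0$ of minimal rank. Every proper closed subrepresentation of $V'$ has rank zero, and hence lies in $V'_{\mathrm{fin}}$. So $V'/V'_{\mathrm{fin}}$ is topologically irreducible. This proves (c).

Finally, let $\mu$ be a continuous $N$-invariant linear functional on $V$, and let $g \in G$. Apply Lemma \ref{Dichotomy} to the nilpotent element $Y = \Ad(g^{-1})\bfe$. It shows that either $\bfe$, or $n(w) - 1$ for some $w \in L$, acts surjectively on the component of $W^0$ indexed by $gJ$. So $\mu$ vanishes on this component, and hence $\mu = 0$. On the other hand, every irreducible subquotient of a principal series representation of $G$ embeds into a principal series representation; this follows from the description of their composition factors in \cite{ST02, KS}. Evaluation at $(0,1)$ then gives a non-zero continuous $N$-invariant functional on it. Such a representation cannot be a quotient of $V$, even after a finite extension of $K$. This completes the proof of (d).
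\end{proof}

\end{document}
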